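# Large gap constants for all β: any number of gaps in the bulk, and the Tracy–Widom tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β > 0 and every m ≥ 1 we find the asymptotics, including the multiplicative constant, of the probability that the Sine_β process has m large gaps. For m = 1 this proves Forrester's conjecture for the Widom–Dyson constant at general β. For β = 2 it proves the formula proposed by Fahs and Krasovsky for arbitrarily many gaps. The same method proves the conjecture of Borot, Eynard, Majumdar and Nadal on the left tail of the Tracy–Widom β law, constant included.

## 1. Introduction

Throughout, β > 0 is fixed and
$$b=\beta/2,\qquad Q=(b-1)^2/b .$$
Let $A$ be a union of $m$ bounded intervals. Let $P_\beta(sA)$ be the probability that the Sine_β process of intensity $1/\pi$ has no point in $sA$. For β = 2 this is the Fredholm determinant of the kernel $\sin s(x-y)/\pi(x-y)$ on $A$. The problem of its large $s$ behaviour goes back to Dyson [Dy].

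### Previous results

*One gap.* The constant term for β = 2 was predicted by Dyson and proved by Krasovsky [Kr] and Ehrhardt [Eh]; see also [DIKZ]. Ehrhardt also treated β = 1, 4. For general β, Valkó and Virág [VV] proved the asymptotics up to an undetermined constant, whose value was conjectured by Forrester [Fo].

*Several gaps, β = 2.* Following Widom [Wi], Deift, Its and Zhou [DIZ] found theta-function asymptotics with an undetermined constant. Fahs and Krasovsky described the splitting of one gap into two [FK1] and then found the constant for $m=2$ [FK2]. They proposed a formula for general $m$ in a footnote of [FK2]. For general β and $m\ge2$, I know of no previous result at this precision.

*Soft edge.* For general β, the leading term of the left tail is due to Ramírez, Rider and Virág [RRV]. The expansion including the constant was known for β = 1, 2, 4 [DIK, BBD] and conjectured for all β in [BEMN].

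Large $N$ expansions of β-ensembles on fixed sets are known [BG, Sh, CJV]. They do not apply to gaps on the microscopic scale.

### Results

Let $\chi_b$ be the constant term in the large $n$ expansion of $F(n)=\sum_{i=0}^{n-1}\log\Gamma(1+ib)$. Explicitly,
$$\chi_b=b\big(\tfrac1{12}-\zeta'(-1)\big)-\tfrac14\log(2\pi b^2)+\frac{\gamma_E}{12b}+\sum_{i\ge1}\varrho(ib),$$
where $\gamma_E$ is Euler's constant and $\varrho(x)=\log\Gamma(1+x)-(x+\frac12)\log x+x-\frac12\log2\pi-\frac1{12x}$. Put
$$C_\beta=3\chi_b+\frac{1-13Q}{12}\log 2 .$$

Fix $e_1<\dots<e_{2m}$ and let $A$ be the union of the *gaps* $A_k=(e_{2k-1},e_{2k})$. Its complement $E$ consists of the *inner bands* $E_j=[e_{2j},e_{2j+1}]$, $1\le j<m$, and the *outer band* $E_m=\mathbb R\setminus(e_1,e_{2m})$.

Let $R=\prod(z-e_i)$. Let $q$ be the monic polynomial of degree $m$ with $\int_{A_k}q/\sqrt{|R|}=0$ for all $k$. It has one zero $z_k$ in each gap. Define $\alpha_2$ by $q/\sqrt R=1+\alpha_2z^{-2}+O(z^{-3})$, and put
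$$\alpha_1=\frac12\int_A\frac{|q|}{\sqrt{|R|}},\qquad \nu_j^*=\frac1\pi\int_{E_j}\frac{|q|}{\sqrt{|R|}},\qquad I=\det\Big(\frac1\pi\int_{A_k}\frac{x^{l-1}dx}{\sqrt{|R|}}\Big)_{k,l=1}^{m-1}.$$

Let $h_j$ be the harmonic measure of $E_j$ in $\mathbb C\setminus E$. Let $\mathfrak g$ be the Green function of that domain, with $\mathfrak g(z,z):=\lim_{w\to z}(\mathfrak g(z,w)+\log|z-w|)$. For $j,l<m$, and with $\mathbb H$ the upper half-plane, put
$$\tau_{jl}=i\int_{\mathbb H}\nabla h_j\cdot\nabla h_l,\qquad \xi_j=1-\sum_{k}h_j(z_k),$$
$$\Lambda=m\log4+\frac32\sum_i\log|q(e_i)|-\sum_{i<j}\log(e_j-e_i)-2\sum_{k<l}\log(z_l-z_k)-\sum_{k,l}\mathfrak g(z_k,z_l).$$
Finally, $\theta(x;\tau)=\sum_{k\in\mathbb Z^{m-1}}e^{2\pi ik\cdot x+\pi ik\cdot\tau k}$.

**Theorem 1.** *For all β > 0 and $m\ge1$, with $x_s=s\nu^*+\frac{b-1}{2b}\xi$, as $s\to\infty$,*
$$\begin{aligned}\log P_\beta(sA)={}&-b\alpha_2s^2+(b-1)\alpha_1s+m\frac{Q-1}4\log s+\log\theta(x_s;\tau/b)\\&+mC_\beta-\frac12\log I-\frac18\sum_i\log|q(e_i)|+\frac Q4\Lambda+O\Big(\frac{\log s}s\Big).\end{aligned}$$
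*Given that $sA$ is empty, let $n\in\mathbb Z^{m-1}$ count the points in $sE_1,\dots,sE_{m-1}$. Its law is within $O(s^{-1}\log s)$ in total variation of the law proportional to $e^{-b(n-x_s)\cdot\mathbf T(n-x_s)}$, where $\mathbf T=i\pi\tau^{-1}$.*

*For one gap the error improves:*
$$\log P_\beta((-s,s))=-\frac\beta4s^2+\Big(\frac\beta2-1\Big)s+\frac{Q-1}4\log s+C_\beta+O(1/s).$$

**Theorem 2.** *Let $\mathrm{TW}_\beta$ be normalized as in [RRV]. For all β > 0, as $x\to\infty$,*
$$\log\mathbb P(\mathrm{TW}_\beta\le-x)=-\frac{\beta x^3}{24}+\frac{\sqrt2}3(b-1)x^{3/2}+\frac{Q-1}8\log x+\chi_b+\frac{1-25Q}{24}\log2+O(x^{-3/2}).$$

In the notation of [Fo], $\chi_b=\frac12\log2\pi-\log\rho_2(1,1/b)$, so these are the constants conjectured in [Fo] and [BEMN]. The values $\chi_1=\zeta'(-1)$, $\chi_{1/2}=\frac12\zeta'(-1)+\frac14\log2$ and $\chi_2=\frac12\zeta'(-1)-\frac7{24}\log2$ reproduce the six known constants for β = 1, 2, 4. For β = 2 and $m=2$, Theorem 1 gives the constant of [FK2]. For β = 2 and general $m$, Thomae's formula $\theta(0;\tau)^4=I^2\prod_{k<l}(e_{2l}-e_{2k})(e_{2l-1}-e_{2k-1})$ turns it into the formula proposed there.

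### Method

We condition the circular β-ensemble on the number of particles in each band. We estimate the derivatives of the free energy in the endpoints, uniformly in the particle number $N$, and integrate them until every band is a point. There Selberg's integral gives the constant.

Several ideas are borrowed:

- Loop equation expansions come from [Jo, BG], and Lemma 5 adapts the moment method of [BMP].
- Integration from a collapsed band was used for β = 2 in [DIKZ, DIK].
- Summing over filling numbers to obtain a theta function comes from [BDE].
- The shape of the order-one term is suggested by formal expansions such as [Ch].

The main new step is a deterministic stability estimate, Lemma 4. It gives optimal fluctuation bounds under the conditioning, with no large deviation input. A lattice inequality, Lemma 11, then controls the sum over filling numbers.

## 2. The circular ensemble with walls

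For $\kappa\ge0$ let $\sigma(z)=\sin(\kappa z)/\kappa$ and $K=\sigma'/\sigma$. At $\kappa=0$ these are $z$ and $1/z$. Let $\mathcal T_d$ be the span of $\sigma(z)^i\cos^{d-i}(\kappa z)$, $0\le i\le d$, with $\mathcal T_{-1}=0$. A nonzero element has at most $d$ zeros modulo $\pi/\kappa$.

A *datum* is a triple $(\kappa,e,\nu)$ with $\nu\in\mathbb R^{m-1}$ and
$$e_1<e_2\le e_3<e_4\le\dots<e_{2m}\le e_1+\pi/\kappa .$$
For $\kappa>0$ all sets are taken modulo $\pi/\kappa$, and $E_m=[e_{2m},e_1+\pi/\kappa]$. A bounded band has centre $c_j$ and half-length $\varepsilon_j\ge0$. The datum is *nondegenerate* if no band is a point. We write $\oint_j$ for $\frac1{2\pi i}$ times the integral around $E_j$, and call it a period.

In Sections 2–5, $R$, $q$ and $z_k$ depend on the datum, as follows. Put
$$R=\prod_i\sigma(z-e_i),\qquad q_0=\prod_k\sigma\Big(z-\frac{e_{2k-1}+e_{2k}}2\Big),\qquad \mathcal P=\{p/R:\ p\in\mathcal T_{2m-2}\}.$$
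For nondegenerate data, $\mathcal P=\{\sum p_iK(z-e_i):\sum p_i=0\}$. Let $r=\sqrt{-R}$ be holomorphic off $E$, with $q_0/r\to\mp i$ as $z\to\pm i\infty$.

As $p$ runs over the above basis of $\mathcal T_{m-2}$, the periods $\oint_jp/r$, $j<m$, form a square matrix. By Vandermonde's identity its determinant has modulus
$$J=\int_{E_1\times\dots\times E_{m-1}}\prod_{j<l}\sigma(x_l-x_j)\prod_j\frac{dx_j}{\pi\sqrt{|R(x_j)|}} .$$
This is positive, and remains so when bands collapse. Hence there is a unique $q\in q_0+\mathcal T_{m-2}$ such that
$$y=q/r\quad\text{satisfies}\quad\oint_jy=\nu_j\quad(j<m).$$
The function $q$ is real, affine in $\nu$, and smooth in the datum. Also $y^2+1\in\mathcal P$.

We use two kinds of data.

* **Type I:** $q$ has a zero $z_k$ in each gap. Then $q=\prod\sigma(z-z_k)$, and the boundary values inside the bands are $y_\pm=\mp i|y|$.
* **Type II:** all inner bands are points, all $\nu_j\ge0$, $(-1)^mq(e_1)>0$ and $q(e_{2m})>0$.

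In type II the numbers $q(e_1),q(c_1),\dots,q(c_{m-1}),q(e_{2m})$ alternate in sign when all $\nu_j>0$, so the datum is then also of type I. By continuity, every type II datum has all $m$ zeros of $q$ in $(e_1,e_{2m})$. Type I is an open condition. Type II is open among data with collapsed inner bands and $\nu\ge0$.

Now let $\kappa>0$ and let $n_1,\dots,n_m$ be positive integers. Put $N=\sum n_j$, $s=\kappa N$, $\nu_j=n_j/s$ and $Y=sy$. Then $\oint_jY=n_j$ for all $j\le m$. The probability that the circular ensemble has exactly $n_j$ points in each $E_j$ is
$$P(n)=\frac{N!}{\prod n_j!}\frac{\Gamma(1+b)^N}{\Gamma(1+bN)}\int_{\prod E_j^{n_j}}\prod_{i<l}|2\sin\kappa(x_i-x_l)|^\beta\prod_i\frac{\kappa\,dx_i}\pi .$$
Let $\mathbb E$ be the corresponding conditional expectation. After rescaling each band to $[-1,1]$, it extends continuously to degenerate data. Define
$$G(z)=\sum_iK(z-x_i),\qquad T=b(G^2-Y^2)+(b-1)G',$$
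$$\nabla_z=\sum_i\big(K(z-x_i)-K(z-e_1)\big)\partial_{x_i}.$$

The addition formula $K(u)K(v)+\kappa^2=K(u-v)(K(v)-K(u))$ shows that the divergence of $\nabla_z$ with respect to the ensemble is $b(G^2+s^2)+(b-1)G'$. In the divergence theorem, the boundary term at $e_i$ is a constant multiple of $K(z-e_i)-K(z-e_1)$. So for every smooth function $\mathsf F$ of the particles we have the *loop equation*
$$z\mapsto\mathbb E[T(z)\mathsf F+\nabla_z\mathsf F]\ \in\ \mathcal P.\tag{1}$$
It holds for degenerate data by continuity. For nondegenerate data, $\mathsf F=1$ gives
$$\mathfrak p:=b(Y^2+s^2)+\mathbb ET=\sum_iK(z-e_i)\,\partial_{e_i}\log P(n).\tag{2}$$
The addition formula also gives
$$\nabla_zG(w)=\mathcal D_wG(z),\qquad \mathcal D_wf(z):=\partial_w\big[K(z-w)(f(z)-f(w))\big]+K(z-e_1)f'(w).\tag{3}$$

## 3. Estimates uniform in N

Fix a datum of type I or II. In this section, constants are uniform over nearby data of the same type and over all $N$ with $s\ge1$.

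Let Ω be the rectangle $[e_1+\delta,e_{2m}-\delta]\times[-1,1]$. In type I, remove from it the open δ-neighbourhoods of the inner bands. Take δ so small that the interior of Ω contains the $m$ zeros of $q$, and in type II also $c_1,\dots,c_{m-1}$.

Write $\|f\|=\max_{\partial\Omega}|f|$; distances refer to this norm. Let $\mathcal H$ be the space of functions holomorphic on Ω with zero periods around the holes. Let $\mathcal F$ be the space of $f$ such that $Rf$ is holomorphic on Ω.

**Lemma 3.** *Each $f\in\mathcal F$ decomposes uniquely as $f=\Pi f+y\,Sf$ with $\Pi f\in\mathcal P$ and $Sf\in\mathcal H$. The decomposition is smooth in the datum, and $\|\Pi f\|+\|Sf\|\le C\|f\|$.*

*Proof.* We need $p\in\mathcal T_{2m-2}$ with $(Rf-p)/(qr)\in\mathcal H$. In type I this means that $Rf-p$ vanishes at $z_1,\dots,z_m$ and that $m-1$ periods vanish. In type II, $qr$ has $2m-1$ zeros in Ω, and the condition is
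$$\int_{\partial\Omega}z^i\,\frac{Rf-p}{qr}\,dz=0,\qquad 0\le i\le 2m-2.$$
Each is a square linear system with smooth coefficients and right side $O(\|f\|)$. It suffices to show that $f=0$ forces $p=0$. In type II, $p$ would have $2m-1$ zeros. In type I, $p/q\in\mathcal T_{m-2}$ and $p/(qr)$ has zero periods, while $J\ne0$. ∎

Call $g$ *admissible* if it is holomorphic off $E$, $g(\bar z)=\overline{g(z)}$, and $\operatorname{Im}g\le0$ on $\mathbb H$. Fix a non-real $z_0\in\partial\Omega$. The Herglotz representation gives
$$|g(z)|\le C|g(z_0)|\quad\text{on any compact set disjoint from }E.\tag{4}$$

**Lemma 4 (stability).** *Every admissible $g$ with $\oint_jg=\nu_j$ for $j<m$ satisfies*
$$\|g-y\|\,(1+\|g\|)\le C\operatorname{dist}(g^2-y^2,\mathcal P).$$

*Proof.* Suppose not. Then there are data converging to the fixed one, and functions $g_l$ with $t_l=\|g_l-y_l\|>0$, for which the distance is $o(t_l(1+t_l))$. We may assume $t_l\to t\in[0,\infty]$. An isolated singularity of an admissible function is at most a simple pole, so $\varphi_l=g_l-y_l\in\mathcal H$.

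*Case $t=0$.* We have $2\varphi_l=S(g_l^2-y_l^2)-S(\varphi_l^2)$, and $S$ annihilates $\mathcal P$. So $t_l\le o(t_l)+Ct_l^2$, a contradiction.

*Case $0<t<\infty$.* By (4), a subsequence converges to an admissible $g\ne y$ with the same inner periods as $y$ and with $g^2+1\in\mathcal P$. Let $h=\operatorname{Im}\int^z(g-y)$ on $\mathbb H$. The function $g-y$ is continuous up to $\mathbb R$, apart from inverse square root singularities at endpoints. So $h$ is continuous up to $\mathbb R$. It is constant on each gap. These constants agree because the periods agree, and we take them to be $0$.

If $\kappa>0$, then $g-y$ is periodic and decays exponentially, so $h$ is periodic and bounded. If $\kappa=0$, then $g-y=O(z^{-2})$, and $g-y$ is imaginary for large real $z$. So $h$ extends by even reflection to a harmonic function near ∞.

In both cases the nonconstant function $h$ attains a nonzero global extremum at a finite interior point $x$ of a band. There $\partial_xh=0$, so $\operatorname{Im}g(x)=\operatorname{Im}y(x)\ne0$. Since $g(x)^2$ is real, $\operatorname{Re}g(x)=0=\operatorname{Re}y(x)$. Thus the normal derivative of $h$ vanishes at $x$, contradicting Hopf's lemma.

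*Case $t=\infty$.* A subsequence of $g_l/t_l$ converges to an admissible $g\ne0$ with zero inner periods and $g^2\in\mathcal P$. Since $g(iu)=O(1/u)$, we have $g=\int(z-x)^{-1}d\mu(x)$ for a finite positive measure $\mu\neq0$.

This is impossible if $\kappa>0$, because $g$ then decays exponentially. If $\kappa=0$, then $g^2$ is rational and positive for large real $z$, so μ has compact support. It has no mass on the inner bands. It has no atom at $e_1$ or $e_{2m}$, where $g^2$ has at most simple poles.

Hence an extreme point $x$ of the support lies in the interior of $E_m$. As we approach $x$ from outside the convex hull of the support, $|g|$ increases. So $g^2(x)>0$, and $g$ has real boundary values near $x$. This contradicts $x\in\operatorname{supp}\mu$. ∎

**Lemma 5.** *Every moment of $W=\operatorname{dist}(G^2-Y^2,\mathcal P)/(s+\|G\|)$ is $O(1)$.*

*Proof.* Put $\mathcal N=(s^2+|G(z_0)|^2)^{1/2}$. By (3), (4) and Cauchy's estimates, $G(w)$, $\nabla_zG(w)$ and their $w$-derivatives are $O(\mathcal N)$ for $z,w$ in a neighbourhood of $\partial\Omega$.

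Choose distinct $\zeta_1,\dots,\zeta_{2m-1}\in\partial\Omega$, and $\ell_i\in\mathcal P$ with $\ell_i(\zeta_j)=\delta_{ij}$. For $z$ in that neighbourhood put
$$X=T(z)-\sum\ell_i(z)T(\zeta_i),\qquad \nabla=\nabla_z-\sum\ell_i(z)\nabla_{\zeta_i}.$$
Then (1) gives $\mathbb E[X\mathsf F+\nabla\mathsf F]=0$. Moreover $|\nabla X|+|\nabla\bar X|\le C\mathcal N^2$ and $|\nabla\mathcal N|\le C\mathcal N$. Taking $\mathsf F=X^{k-1}\bar X^k\mathcal N^{-2k}$ and using $\mathcal N\ge1$, we get
$$\mathbb E|X/\mathcal N|^{2k}\le C_k\,\mathbb E\big[|X/\mathcal N|^{2k-2}+|X/\mathcal N|^{2k-1}\big].$$
The left side is finite, so it is $O(1)$ by Hölder's inequality. Since $X$ is holomorphic in $z$, the mean value inequality gives the same bound for $\|X\|/\mathcal N$. Finally, $W\le C(1+\|X\|/\mathcal N)$. ∎

Put $\varphi=G-Y$. Lemma 4 with $g=G/s$ gives $\|\varphi\|\le CW$. Therefore
$$\mathbb E\|\varphi\|^k\le C_k\quad\text{for all }k.\tag{5}$$
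Applying this with a smaller δ gives the same bound for derivatives of φ. Define
$$\omega=Sy',\qquad B(z,w)=-\tfrac12(S\mathcal D_wy)(z),\qquad B(z)=B(z,z),$$
$$\mathfrak p_0=b(Y^2+s^2)+(b-1)\Pi Y'+\Pi\big(B+\tfrac Q4(\omega^2-2\omega')\big).$$
By uniqueness in Lemma 3, these do not depend on δ, nor on the type when a datum has both types.

**Proposition 6.** *The coefficients of $R(\mathfrak p-\mathfrak p_0)\in\mathcal T_{2m-2}$ are $O(1/s)$, uniformly in $N$ and on compact sets of data of either type.*

*Proof.* We have $T=2bs\,y\varphi+(b-1)s\,y'+b\varphi^2+(b-1)\varphi'$. Apply $S$ to (1), first with $\mathsf F=1$ and then with $\mathsf F=G(w)-\mathbb EG(w)$. By (3) and (5), for $z,w\in\partial\Omega$,
$$\mathbb E\varphi=\frac{1-b}{2b}\,\omega+O(1/s),\qquad b\operatorname{Cov}(\varphi(z),\varphi(w))=B(z,w)+O(1/s).$$
Here the covariance is complex bilinear. Shrinking δ again justifies differentiating the first estimate, so
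$$\mathbb E[b\varphi^2+(b-1)\varphi']=B+\tfrac Q4(\omega^2-2\omega')+O(1/s).\tag{6}$$
Now use $\mathbb ET=\Pi\,\mathbb ET$ and $\Pi(y\,\mathbb E\varphi)=0$. ∎

## 4. An explicit primitive

Consider a nondegenerate type I datum. Put
$$\eta=\frac{y'}y-\omega=\frac{\Pi y'}y,\qquad M_i=|\operatorname{Res}_{e_i}Y^2|=\frac{s^2q(e_i)^2}{|R'(e_i)|},\qquad U(x)=\int_{e_1}^xY\,1_A .$$
The function η changes sign across the bands, has residue $1$ at each $z_k$, and has period $-1$ around each bounded band. Define
$$\Phi_2=\sum_{j<m}n_jU|_{E_j}-\frac s\pi\int_{e_1}^{e_{2m}}U,\qquad\Phi_1=\frac12\int_A|Y|,$$
$$H=\sum_k\lim_{\delta\to0}\Big(\frac12\int_{x\in A_k,\ |x-z_k|>\delta}\operatorname{sgn}(z_k-x)\,\eta(x)\,dx-\log\delta\Big),$$
$$\Phi_0=H-\sum_k\log|Y'(z_k)|+\frac12\sum_i\log4M_i,$$
$$\Phi=b\Phi_2+(b-1)\Phi_1+\frac Q4\Phi_0-\frac12\log J-\frac18\sum_i\log|s\,q(e_i)| .\tag{7}$$
For fixed $s$ and $n_1,\dots,n_{m-1}$, these expressions are continuous at $\kappa=0$. Counting powers shows that Φ, like $P(n)$, is invariant under $(\kappa,e,s)\mapsto(\kappa/t,te,s/t)$.

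For $\kappa>0$, Liouville's theorem gives $Y=\int K(z-x)\,d\mu$ and $\eta=\int K(z-x)\,d\lambda$. Here $\mu=|Y|dx/\pi$ on $E$. The signed measure λ has a unit atom at each $z_k$ and mass $-1$ on each band. The logarithmic potentials of μ and λ are constant on each band, and have derivatives $Y$ and η on the gaps. Write $\mathcal I(\mu,\mu')=\iint_{x\ne x'}\log|\sigma(x-x')|\,d\mu\,d\mu'$. Since $\log|2\sin\kappa x|$ has mean zero,
$$\Phi_2=\mathcal I(\mu,\mu)+N^2\log2\kappa,\qquad\Phi_1=\mathcal I(\mu,\lambda)=\int\log|y|\,d\mu,\qquad H=\mathcal I(\lambda,\lambda).\tag{8}$$

**Proposition 7.** *For fixed $\kappa>0$ and $n$, we have $\mathfrak p_0=\sum_iK(z-e_i)\,\partial_{e_i}\Phi$.*

*Proof.* A dot denotes the derivative in a direction $\dot e$.

**Step 1: a transport field.** The function $\dot Y$ has no periods and decays exponentially. So it has a periodic primitive $\mathcal Y$ off $E$, bounded at $\pm i\infty$.

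Near $E_j$ put $z=c_j+\frac12\varepsilon_j(t+1/t)$. Then $Y$ and $\dot Y\,dz$ are meromorphic near $|t|=1$ and odd under $t\mapsto1/t$. Their poles are at $t=\pm1$, of order one and at most two respectively, and $Y$ has no zeros. So for a suitable constant $C_j$, the function $v=(C_j-\mathcal Y)/Y$ is even and holomorphic in $t$. It is therefore holomorphic in $z$ near $E_j$.

We have $\dot Y=-(vY)'$. Comparing polar parts in $(Y^2)^{\cdot}=-v'Y^2-(vY^2)'$ gives
$$v(e_i)=\dot e_i,\qquad v'(e_i)=-(\log M_i)^{\cdot}.\tag{9}$$

Write $\oint=\sum_{j\le m}\oint_j$ and $\langle f\rangle=\oint fv$. Let $f$ be periodic, holomorphic off $E$, and zero at $\pm i\infty$. Then $Sf$ has the same properties and no periods, so $\langle Y\,Sf\rangle=-\oint\mathcal Y\,Sf=0$. Hence
$$\langle f\rangle=\langle\Pi f\rangle=\sum_i\dot e_i\operatorname{Res}_{e_i}\Pi f.$$
Since $\Pi Y'=Y\eta$, we must prove
$$\dot\Phi=b\langle Y^2\rangle+(b-1)\langle Y\eta\rangle+\tfrac Q4\langle\omega^2-2\omega'\rangle+\langle B\rangle .$$

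**Step 2: the energies.** For real $u$ let $\mu_u=\mu+u\lambda$. Redistributing mass within a band does not change $\mathcal I(\mu_u,\mu_u)$ to first order, because the potential is constant there. We may therefore compute the variation by moving $\mu_u$ with a velocity $\tilde v$ that is affine near each band and constant near each atom:
$$\mathcal I(\mu_u,\mu_u)^{\cdot}=\iint_{x\ne x'}(\tilde v(x)-\tilde v(x'))K(x-x')\,d\mu_u\,d\mu_u=\sum_{x\in\{e_i,z_k\}}\dot x\operatorname{Res}_x(Y+u\eta)^2 .$$
The last two expressions both equal $\frac1{2\pi i}$ times the integral of $\tilde v\,(Y+u\eta)^2$ around the support. Write $\eta=(z-z_k)^{-1}+\eta_k+O(z-z_k)$. Comparing powers of $u$ gives
$$\dot\Phi_2=\langle Y^2\rangle,\qquad\dot\Phi_1=\langle Y\eta\rangle,\qquad\dot H=\langle\eta^2\rangle+2\sum\eta_k\dot z_k .$$

**Step 3: the ω term.** Put $\ell=Y'/Y$ and $\psi=\dot Y/Y=-v'-\ell v$. Substituting $\omega=\ell-\eta$ and integrating by parts,
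$$\langle\omega^2-2\omega'\rangle=\langle\eta^2\rangle+\oint\ell v'+\oint(2\eta-\ell)\psi .$$
By (9), the middle term is $\frac12\sum(\log M_i)^{\cdot}$. The last term is minus the sum of the residues at the $z_k$. If $\ell=(z-z_k)^{-1}+\ell_k+O(z-z_k)$, then
$$\psi=-\frac{\dot z_k}{z-z_k}+(\log|Y'(z_k)|)^{\cdot}-\ell_k\dot z_k+O(z-z_k).$$
The residue at $z_k$ is thus $(\log|Y'(z_k)|)^{\cdot}-2\eta_k\dot z_k$. With Step 2, this gives $\langle\omega^2-2\omega'\rangle=\dot\Phi_0$.

**Step 4: the B term.** Put $\mathcal K(z,w)=2B(z,w)+\sigma(z-w)^{-2}$. By (3),
$$y(z)\mathcal K(z,w)\in\partial_w[K(z-w)y(w)]-K(z-e_1)y'(w)+\mathcal P .$$
So, as a function of $z$, $\mathcal K$ is periodic, vanishes at $\pm i\infty$, has no periods, and has principal part $(z-w)^{-2}$ at $w$. Also $r\mathcal K$ has no other singularity. Since $J\ne0$, these properties determine $\mathcal K$.

Let $R_1=\prod_k\sigma(z-e_{2k-1})$ and $\gamma=R_1/r$. For $j,l<m$ let $p_j\in\mathcal T_{m-2}$ satisfy $\oint_lp_j/r=\delta_{jl}$. Then
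$$\mathcal K(z,w)=\mathcal K_0(z,w)-\sum_{j<m}\frac{p_j(z)}{r(z)}\oint_j\mathcal K_0(\cdot,w),\qquad\mathcal K_0(z,w)=\frac{\gamma(z)/\gamma(w)+\gamma(w)/\gamma(z)}{2\sigma(z-w)^2},$$
and hence
$$B(z)=\frac14\Big(\frac{\gamma'}\gamma\Big)^2-\frac12\sum_{j<m}\frac{p_j(z)}{r(z)}\oint_j\mathcal K_0(\cdot,z).$$
The contours may enclose $z$, since $\mathcal K_0$ has no residue. So $B$ is meromorphic, with poles only at the $e_i$, and leading terms $\frac1{16}(z-e_i)^{-2}$.

Let $a=e_i$ with $i$ odd. Let $\Sigma_1$ and $\Sigma_2$ be the sums of $K(a-e_l)$ over odd $l\neq i$ and over even $l$, respectively. Then
$$\operatorname{Res}_aB=\frac{\Sigma_1-\Sigma_2}8-\frac Z4,\qquad Z=\sum_{j<m}\frac{p_j(a)}{R_1'(a)}\oint_j\frac{R_1(z)}{\sigma(z-a)^2r(z)} .$$
Jacobi's formula gives $2\partial_a\log J=\sum_j\oint_jK(z-a)p_j/r$. So $2\partial_a\log J-Z$ is the trace of the following endomorphism of $\mathcal T_{m-2}$:
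$$p\mapsto K(z-a)p(z)-\frac{p(a)R_1(z)}{R_1'(a)\sigma(z-a)^2}.$$
Use the basis $\sigma(z-a)^l\cos^{m-2-l}\kappa(z-a)$. For $l\ge1$, the $l$-th element is sent to the $(l-1)$-th. The image of the zeroth element has value $-\Sigma_1$ at $a$. So the trace is $-\Sigma_1$, and
$$\operatorname{Res}_aB=-\tfrac18(\Sigma_1+\Sigma_2)-\tfrac12\partial_a\log J .$$
The same holds at even endpoints, because exchanging odd and even endpoints replaces γ by $-1/\gamma$. By (9),
$$\langle B\rangle=\Big(-\frac1{16}\sum_i\log M_i-\frac1{16}\sum_i\log|R'(e_i)|-\frac12\log J\Big)^{\cdot}.$$
This is the derivative of the last two terms of (7). ∎

## 5. The constant of integration

Put $d(n)=bn^2+(1-b)n$ and $\tilde F(n)=\sum_{i=0}^{n-1}\log\Gamma(2+(n+i-1)b)$. Put also
$$L(n)=\tfrac b2n^2\big(\log bn-\tfrac32\big)+\tfrac{1-b}2\,n(\log bn-1).$$
Then
$$\begin{aligned}F(n)&=L(n)+\tfrac n2\log2\pi+\tfrac{Q-1}{12}\log n+\chi_b+O(1/n),\\ \tilde F(n)&=3L(n)+\tfrac n2\log2\pi+\Big(2bn^2+3(1-b)n+\tfrac{13Q-1}{12}\Big)\log2+O(1/n).\end{aligned}\tag{10}$$
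The first line follows by summing Stirling's formula. For the second, the midpoint Euler–Maclaurin formula gives
$$\tilde F(n)=\frac1b\int_{bn}^{2bn}\log\Gamma\Big(x+2-\frac{3b}2\Big)dx-\frac b{24}\log2+O(1/n),$$
and we insert Stirling's formula.

Let $D=\log P(n)-\Phi$.

**Lemma 8.** *Fix $\kappa>0$ and $n$, and let nondegenerate data tend to a type I datum.*

*(a) If just one $\varepsilon_j\to0$, then $\Phi-d(n_j)\log\varepsilon_j$ stays bounded.*

*(b) If all $m$ bands collapse, then $D$ tends to $mC_\beta+\frac{m-1}2\log b+O(\sum_j1/n_j)$. The implied constant depends only on β.*

*Proof.* On a collapsing band, $\mu/n_j$ and $-\lambda$ have density $1+o(1)$ with respect to the arcsine law. That law has logarithmic potential $\log(\varepsilon_j/2)$ on the band. At both ends, $M_i\sim n_j^2/2\varepsilon_j$. By (8), up to bounded terms, $\Phi_2$, $\Phi_1$, $H$ and $\frac12\sum\log M_i$ equal $n_j^2$, $-n_j$, $1$ and $-1$ times $\log\varepsilon_j$. All other terms are bounded. This proves (a).

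For (b), we omit $o(1)$ terms. Put
$$[cc]=\sum_{j\ne l}\log|\sigma(c_j-c_l)|,\quad [zz]=\sum_{k\ne l}\log|\sigma(z_k-z_l)|,\quad[cz]=\sum_{j,k}\log|\sigma(c_j-z_k)|.$$
In the limit, $Y=\pm sq/\prod\sigma(z-c_j)$ has residues $n_j$. So $\sum\log n_j=m\log s+[cz]-[cc]$. Furthermore,
$$H=\sum\log\frac{\varepsilon_j}2+[cc]+[zz]-2[cz],\qquad\sum\log|Y'(z_k)|=m\log s+[zz]-[cz],$$
$$\log J=-\tfrac12[cc],\qquad\sum\log|sq(e_i)|=2\sum\log n_j+2[cc].$$
In particular $\Phi_0=\sum\log n_j$. With $\mathcal C=b\sum_{j\ne l}n_jn_l\log|2\sin\kappa(c_j-c_l)|$, we obtain
$$\Phi=\mathcal C+\sum_j\Big[d(n_j)\log\kappa\varepsilon_j+(b-1)n_j\log\frac{2n_j}N+\frac{Q-1}4\log n_j\Big].$$

Selberg's integral is
$$\int_{[0,1]^n}\prod_{i<l}|x_i-x_l|^\beta dx=e^{3F(n)-\tilde F(n)}\frac{\Gamma(1+bn)}{\Gamma(1+b)^n}.$$
It gives
$$\log P(n)=\mathcal C-\log\frac{\Gamma(1+bN)}{N!}+\sum_j\Big[d(n_j)\log4\kappa\varepsilon_j-n_j\log2\pi+3F(n_j)-\tilde F(n_j)+\log\frac{\Gamma(1+bn_j)}{n_j!}\Big].$$
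Subtract, and use (10) together with
$$\log\frac{\Gamma(1+bn)}{n!}=(b-1)n\log n+(b\log b-b+1)n+\tfrac12\log b+O(1/n).$$
Everything cancels except the stated constant. ∎

**Lemma 9.** *The function $D$ extends continuously to degenerate type I data. Near a fixed datum of either type, among data of that type, the following bounds hold uniformly in $N$ and $s\ge1$. At an endpoint of a band that is not a point in the fixed datum, $|\partial_{e_i}D|\le C/s$. For a band that is a point in the fixed datum,*
$$|\partial_{c_j}D|\le C/s,\qquad|\partial_{\varepsilon_j}D|\le C\min\big((s\varepsilon_j)^{-1},s^2\big)\quad(\varepsilon_j>0).$$

*Proof.* By (2) and Proposition 7, for nondegenerate data,
$$\partial_{e_i}D=\operatorname{Res}_{e_i}(\mathfrak p-\mathfrak p_0),\quad\partial_{c_j}D=\oint_j(\mathfrak p-\mathfrak p_0),\quad\varepsilon_j\partial_{\varepsilon_j}D=\oint_j(z-c_j)(\mathfrak p-\mathfrak p_0).\tag{11}$$
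The right sides extend continuously to degenerate data, and they are $O(1/s)$ by Proposition 6. We claim that the last one is also $O(s^2\varepsilon_j)$.

On a small fixed circle around $E_j$, write $G=n_j/(z-c_j)+G_1+G_2$, where $G_2$ is holomorphic inside and $G_1,G_1'=O(s\varepsilon_j)$. By (4) and (5), $\mathbb E|G|=O(s)$ there. Hence $\oint_j(z-c_j)\mathfrak p=d(n_j)+O(s^2\varepsilon_j)$.

By smoothness, $\oint_j(z-c_j)\mathfrak p_0$ is within $O(s^2\varepsilon_j)$ of its value at $\varepsilon_j=0$. By Proposition 7 and Lemma 8(a), that value is $d(n_j)$. By continuity, this remains true when other bands are points. The claim follows.

For fixed $n$, the function $D$ is thus locally Lipschitz up to the degenerate data, and it extends continuously. The identities (11) for the remaining variables pass to the limit. ∎

Fix $s$ and let $N\to\infty$ with $\kappa=s/N$. The circular ensemble converges to Sine_β with intensity $s/\pi$ [KS, Na]. So $P(n)$ converges to $P_\infty(n)$, the probability that this process has no point in $A$ and $n_j$ points in $E_j$ for each $j<m$.

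**Proposition 10.** *Let $e$ and $\nu^*$ be as in Theorem 1. For large $s$, and $n/s$ in a small neighbourhood of $\nu^*$,*
$$\log P_\infty(n)=\Phi|_{\kappa=0}+mC_\beta+\tfrac{m-1}2\log b+O(s^{-1}\log s).$$
*For $m=1$ the error is $O(1/s)$.*

*Proof.* Keeping $N$ and $n$ fixed, we deform the datum in two stages until all bands are points.

**Stage 1: collapsing the inner bands.** This stage is absent if $m=1$. The datum $(0,e,\nu^*)$ is of type I, and its $q$ is that of Theorem 1. The Schwarz–Christoffel map $\int q/\sqrt R$ sends $\mathbb H$ onto $\mathbb H$ minus $m$ vertical slits. The band $E_j$ goes to the floor, of width $\pi\nu_j^*$, between two consecutive slits.

For $t\in[0,\infty]$, lower these $m-1$ floors to depth $t$, extending the slits downwards as walls. Let $\Theta_t$ map $\mathbb H$ conformally onto the new polygon, with $\Theta_t-\Theta_0\to0$ at infinity. By the Schwarz–Christoffel formula,
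$$\Theta_t'=\frac{\prod_k(z-z_k(t))}{\sqrt{\prod_i(z-e_i(t))}}=1+O(z^{-2}).$$
The preimages $z_k(t)$ of the tips lie in the gaps, and the widths of the floors are unchanged. Hence $(0,e(t),\nu^*)$ is of type I, with $y=-i\Theta'_t$. At $t=\infty$ the inner bands are points.

The prevertices are continuous on $[0,\infty]$, by Carathéodory's kernel theorem and reflection across the sides. By openness, we may replace $e(t)$ by a polygonal path that is nondegenerate except at its endpoint $e^\infty$.

For large $N$, the data $(s/N,e(t),n/s)$ along this path stay in a fixed compact set of type I. By Lemma 9, $D$ changes by at most
$$\frac Cs+C\int_0^1\min\big((s\varepsilon)^{-1},s^2\big)\,d\varepsilon=O(s^{-1}\log s).$$

**Stage 2: collapsing the outer band.** Keep $e^\infty$ fixed and increase κ from $s/N$ to $\kappa_1=\pi/(e^\infty_{2m}-e^\infty_1)$. The data are $(\kappa,e^\infty,un/s)$ with $u=s/(\kappa N)\le1$. Since $u\kappa=s/N$, for large $N$ they lie close to the compact set
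$$\{(0,e^\infty,u\nu^*):0\le u\le1\}\ \cup\ \{(\kappa,e^\infty,0):0\le\kappa\le\kappa_1\}.$$
This set is of type II. For $\nu=0$ this holds because $q=\sigma(z-\frac{e_1+e_{2m}}2)\prod_{j<m}\sigma(z-c_j)$. On the first segment it holds because it holds at both ends and $q$ is affine in ν.

Lemma 9 therefore applies with large parameter $\kappa N$. Scale invariance gives $\kappa\partial_\kappa D=e_1\partial_{e_1}D+e_{2m}\partial_{e_{2m}}D+\sum_{j<m}c_j\partial_{c_j}D$. So $|\partial_\kappa D|\le C/(\kappa^2N)$ away from $\kappa_1$, while near $\kappa_1$,
$$|\partial_\kappa D|\le C\min\big((N(\kappa_1-\kappa))^{-1},N^2\big).$$
The total change is $O(1/s+N^{-1}\log N)$.

At $\kappa_1$, Lemma 8(b) evaluates $D$ up to $O(1/s)$. Now let $N\to\infty$. ∎

## 6. Proof of Theorem 1

### The terms near the maximum

Let $\kappa=0$ and $n=s\nu^*+\delta$, with $|\delta|=O(\log s)$. From now on $q$ and $z_k$ are those of Theorem 1.

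Call the mass of $\Delta f/2\pi$ on a band the *charge* of $f$ there. By Green's formula, $h_l$ has charge $-(\mathbf T^{-1})_{jl}$ on $E_j$. So the bounded harmonic function that vanishes on $E_m$, is constant on each inner band, and has charges δ there is $-\sum_j(\mathbf T\delta)_jh_j$. Consequently
$$U=sU_*-\sum_j(\mathbf T\delta)_jh_j,$$
where $U_*$ corresponds to $(s,n)=(1,\nu^*)$. On $\mathbb R$ we have $U_*=\operatorname{Im}\Theta_0$. Thus $U_*$ vanishes on $E$, and Cauchy's formula gives $\frac1\pi\int U_*=\alpha_2$.

The bilinear form $\sum n_j'U|_{E_j}-\frac{s'}\pi\int U$ in $(s,n)$ and $(s',n')$ is symmetric. Indeed it is a mutual energy for $\kappa>0$, and it is continuous at $\kappa=0$. Since $U_*$ vanishes on $E$, the cross terms vanish, and
$$\Phi_2=-\alpha_2s^2-\delta\cdot\mathbf T\delta .$$
From $\Phi_1=\sum_k\max_{A_k}U-\sum_jU|_{E_j}$ we get
$$\Phi_1=\alpha_1s+\xi\cdot\mathbf T\delta+O(|\delta|^2/s).$$

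The remaining terms of (7) may be evaluated at $\delta=0$, with error $O(|\delta|/s)$. Let $V=\operatorname{Re}\int\eta$, normalized to vanish on $E_m$. Then $V+\sum_k\mathfrak g(\cdot,z_k)$ is bounded and harmonic, with charges $-\xi$. So it equals $\sum_j(\mathbf T\xi)_jh_j$. It follows that
$$H=-\sum_{k,l}\mathfrak g(z_k,z_l)-\xi\cdot\mathbf T\xi,\qquad\Phi_0=m\log s+\Lambda-\xi\cdot\mathbf T\xi .$$
The three terms containing $\mathbf T$ form a perfect square. Proposition 10 becomes
$$\log P_\infty(n)=\Xi_s+\frac{m-1}2\log b-\frac12\log J-b(n-x_s)\cdot\mathbf T(n-x_s)+O\Big(\frac{\log s+|\delta|^2}s\Big).\tag{12}$$
Here $\Xi_s$ is the right side of the main formula of Theorem 1, without $\log\theta$, $-\frac12\log I$ and the error term.

### The other terms

For $k\in\mathbb Z^m$, let $p(k)=P_\infty(n)$ with $n_j=k_{j+1}-k_j$. It is zero if some $n_j<0$. Write ∨ and ∧ for the coordinatewise maximum and minimum.

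**Lemma 11.** $p(k)\,p(k')\le p(k\vee k')\,p(k\wedge k')$.

*Proof.* It suffices to treat finite $N$. Lift configurations to $x\in\mathbb R^N$, extended by $x_{i+N}=x_i+\pi/\kappa$, with weight
$$w(x)=\prod_{1\le i<l\le N}\big(\sigma1_{(0,\pi/\kappa)}\big)(x_l-x_i)^\beta .$$
Each factor is a log-concave function of a difference of coordinates. So $w(x)w(x')\le w(x\vee x')w(x\wedge x')$.

Let $X_k$ be the set of $x$ with $x_{k_j}\le e_{2j-1}$ and $x_{k_j+1}\ge e_{2j}$ for all $j$. Each configuration counted by $P(n)$ has exactly one increasing labelling in $X_k$. So $\int_{X_k}w$ is a fixed multiple of $P(n)$.

If $x\in X_k$ and $x'\in X_{k'}$ are increasing, then $x\wedge x'\in X_{k\vee k'}$ and $x\vee x'\in X_{k\wedge k'}$. Now apply the four functions theorem of Ahlswede and Daykin, in its continuous form [KR]. It states that if $f_i\ge0$ and $f_1(x)f_2(x')\le f_3(x\vee x')f_4(x\wedge x')$ on $\mathbb R^N$, then $\int f_1\int f_2\le\int f_3\int f_4$. ∎

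Let $k^*$ correspond to a lattice point nearest to $s\nu^*$. Let $\mathsf M(l)$ be the maximum of $p(k^*+u)/p(k^*)$ over $u\in\mathbb Z^m$ with $\min u_j=0$ and $\max u_j=l$. There are at most $(l+1)^m$ such $u$, and each $n$ corresponds to exactly one pair $(l,u)$.

Put $l_0=\lceil\log s\rceil$. By (12), $\mathsf M(l)\le Ce^{-cl^2}$ for $l\le l_0$. Apply Lemma 11 to $k^*+u$ and $k^*+l_0(1,\dots,1)$. Since $p$ is invariant under adding $(1,\dots,1)$, we get
$$\mathsf M(l)\le\mathsf M(l_0)\,\mathsf M(l-l_0)\qquad(l\ge l_0).$$
So the terms with $l\ge l_0$ have total relative weight $O(1/s)$.

We may therefore sum the Gaussian in (12) over all of $\mathbb Z^{m-1}$, with relative error $O(s^{-1}\log s)$. This also proves the statement about the conditional law. Poisson summation gives
$$\sum_ne^{-b(n-x_s)\cdot\mathbf T(n-x_s)}=(\pi/b)^{(m-1)/2}(\det\mathbf T)^{-1/2}\,\theta(x_s;\tau/b).$$
Finally, $\mathbf T_{jl}=-\sum_{k\le j}\int_{A_k}p_l/r$, with $p_l$ as in Section 4. Hence $J\det\mathbf T=\pi^{m-1}I$, and Theorem 1 follows. ∎

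## 7. Proof of Theorem 2

Consider the Laguerre ensemble with density proportional to $\prod_{i<l}|\lambda_i-\lambda_l|^\beta\prod e^{-b\lambda_i}$ on $(0,\infty)^N$. By the Laguerre limit theorem of [RRV], with second parameter $N-1+2/\beta$,
$$\frac{\lambda_{\max}-4N}{2^{4/3}N^{1/3}}\ \Rightarrow\ \mathrm{TW}_\beta .$$
Let $\mathsf P(u)=\mathbb P(\lambda_{\max}\le4Nu)$ for $0<u<1$, and condition on this event.

### The loop equation

Put
$$x_i=\frac{\lambda_i-4Nu}{2N(1-u)},\qquad a=\frac{1-u}{1+u},\qquad s=N(1-u)\sqrt a .$$
We assume $s\ge1$. The $x_i$ lie in $[e_1,0]$, where $e_1=1-1/a$. Redefine
$$K(z)=\frac1z,\qquad R=z(1-a+az),\qquad\mathcal P=\mathbb C\cdot R^{-1},$$
$$y=\frac{1-z}{\sqrt R},\qquad Y=sy,\qquad G=\sum_i\frac1{z-x_i}-N(1-u).$$
Define $T$ and $\nabla_z$ as before. By partial fractions,
$$Y^2=N^2(1-u)^2-\frac{2N^2(1-u)}{z-e_1}+\frac{s^2}R .$$
It follows that the divergence of $\nabla_z$ is $T+bs^2/R$. The only boundary term is at $0$, where the vector field equals $(1-a)/R$. So (1) and (3) hold. Taking $\mathsf F=1$ and $z=1$ gives
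$$a\,u\,\partial_u\log\mathsf P=bs^2+\mathbb ET(1).\tag{13}$$

Let Ω be a closed disc in $\{\operatorname{Re}z>0\}$, centred on $\mathbb R$, whose interior contains $[1,2]$. Lemma 3 holds with $\Pi f=f(1)/R$, uniformly for $a\in[0,1]$.

### The fluctuation bound

We show that (5) holds uniformly in $a$. For dyadic $\rho\ge1$ put $G_\rho(z)=\rho G(\rho z)$ and
$$Y_\rho(z)=\rho Y(\rho z)=s_\rho\frac{1/\rho-z}{\sqrt{R_\rho(z)}} .$$
Here $R_\rho$ has the same form as $R$, with another $a\in[0,1]$, and $s_\rho\ge s\rho$. Put
$$\mathcal N_\rho=s_\rho+\|G_\rho\|,\qquad W_\rho=\operatorname{dist}(G_\rho^2-Y_\rho^2,\ \mathbb C\cdot R_\rho^{-1})/\mathcal N_\rho .$$
The proof of Lemma 5 used only (1), (3) and (4), which hold after rescaling. So the $W_\rho$ have uniformly bounded moments. We need two deterministic claims.

*(i) There is a dyadic $\rho_0$ such that, if $\rho\ge\rho_0$ and $G_\rho$ vanishes somewhere in $[1,2]$, then $\mathcal N_\rho\le CW_\rho$.*

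Otherwise, along a sequence with $\rho\to\infty$, we would have $G_\rho/\mathcal N_\rho\to g$, $s_\rho/\mathcal N_\rho\to\vartheta$ and $R_\rho\to R_\infty$. The limits satisfy $\vartheta+\|g\|=1$ and $g^2=(\vartheta^2z^2+c)/R_\infty$. The numerator has a double zero in $[1,2]$. This forces $\vartheta=c=0$, a contradiction.

*(ii) If $G(\rho_0)\le0$, then $\|G-Y\|\le CW_1$.*

Follow the proof of Lemma 4. The case $t=0$ is unchanged. If $0<t<\infty$, the limit satisfies $g^2=((z-1)^2+c)/R$ and is holomorphic for $\operatorname{Re}z>0$. The numerator has a root with real part at least $1$, which must be double. So $c=0$ and $g=\pm y$. Since $g$ is nonincreasing on $(0,\infty)$, we get $g=y$, a contradiction. If $t=\infty$, the limit is $c/\sqrt R$, with $c>0$ by monotonicity. This contradicts $g(\rho_0)\le0$.

If $G(\rho_0)>0$, then (i) applies for some ρ, because $G(+\infty)<0$. The Schwarz–Pick lemma gives $|G(i)|\le\rho|G(i\rho)|$. With (4), this yields $\|G-Y\|\le C\mathcal N_\rho\le CW_\rho$. Also $W_\rho\ge c\mathcal N_\rho\ge c\rho$. In all cases, therefore,
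$$\|G-Y\|^k\le C_k\Big(W_1^k+\sum_\rho\rho^{-1}W_\rho^{k+1}\Big).$$
This proves (5). The proof of (6) now applies unchanged, and (6) holds at $z=1$ by the maximum principle.

### Integration

We have
$$\omega=\frac{1-R^{-1/2}}{z-1}-\frac{R'}{2R},\qquad \mathcal D_1y=\frac{1-R^{-1/2}}{z-1}-\frac1{z-e_1}.$$
Taylor expansion at $1$ gives $\omega(1)=0$, $\omega'(1)=(1-a)^2/8$ and $B(1)=(1-a)^2/16$. Also $Y(1)=0$ and $Y'(1)=-s$. With $w=\sqrt{1-u^2}$, equations (6) and (13) give
$$u\,\partial_u\log\mathsf P=bN^2(1-u)^2+(1-b)Nw+\frac{1-Q}4\frac{u^2}{w^2}+O\big(N^{-1}(1-u)^{-5/2}\big).$$
The explicit part is $u\Psi'(u)$, where
$$\Psi=bN^2\Big(\log u-2u+\frac{u^2}2+\frac32\Big)+(1-b)N\Big(w+\log\frac u{1+w}\Big)+\frac{Q-1}4\log w .$$

For $u\le\frac12$ the error is also $O(N^2u)$. Indeed, scaling gives $u\partial_u\log\mathsf P=d(N)-b\,\mathbb E\sum\lambda_i$, and both this and $u\Psi'$ equal $d(N)+O(N^2u)$. Hence $\log\mathsf P-\Psi$ differs from its limit at $u=0$ by
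$$O\big(N^{-1}\log N+N^{-1}(1-u)^{-3/2}\big).$$

The Laguerre normalizing constant is $b^{-d(N)}e^{2F(N)}\Gamma(1+bN)/\Gamma(1+b)^N$. With Selberg's integral this gives, as $u\to0$,
$$\log\mathsf P=d(N)\log(4bNu)+F(N)-\tilde F(N)+o(1).$$
By (10), the limit of $\log\mathsf P-\Psi$ at $u=0$ is
$$\frac{Q-1}{12}\log N+\chi_b+\frac{1-13Q}{12}\log2+O(1/N).$$

Now take $1-u=(2N)^{-2/3}x$ with $x$ large and fixed. Then $s\ge1$ on the whole range of integration. As $N\to\infty$,
$$\Psi=-\frac{bx^3}{12}+\frac{\sqrt2}3(b-1)x^{3/2}+\frac{Q-1}8\log\big(2^{1/3}N^{-2/3}x\big)+o(1).$$
Adding the last two displays, the $\log N$ terms cancel. We obtain Theorem 2 at continuity points of the distribution function, and hence everywhere by monotonicity. ∎
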